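# The dynamical decay rates of the supercritical almost Mathieu operator at every irrational frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the upper and lower exponential decay rates in expectation of the almost Mathieu operator for every coupling $\lambda>1$ and every irrational frequency $\alpha$. They are $\ln\lambda$ and $\max\{\ln\lambda-2\beta,0\}$, where $\beta$ is the exponential rate of rational approximation of $\alpha$. In the range $\beta<\ln\lambda<2\beta$, where Anderson localization still holds almost surely, we find the critical order above which the phase-averaged dynamical moments diverge.

## 1. Introduction

Let $\lambda>1$, let $\alpha$ be irrational with continued fraction denominators $q_k$, and put
$$(H_\theta u)(x)=u(x+1)+u(x-1)+2\lambda\cos2\pi(\theta+x\alpha)\,u(x),$$
$$L=\ln\lambda,\qquad \beta=\limsup_{k\to\infty}\frac{\ln q_{k+1}}{q_k}\in[0,\infty].$$
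The case $\lambda<-1$ reduces to this one by shifting $\theta$. Define
$$Q_\theta(n)=\sup_{|f|\le1}|f(H_\theta)(0,n)|,\qquad K_\theta(n)=\sup_{t\in\mathbb R}|e^{-itH_\theta}(0,n)|,$$
and let $Q(n),K(n)$ be their integrals over $\theta\in[0,1]$. These integrals are even in $n$, and $K\le Q\le1$. When $H_\theta$ has pure point spectrum, $Q_\theta(n)=\sum_\varphi|\varphi(0)\varphi(n)|$, summed over an orthonormal eigenbasis. The decay rates in expectation are
$$\gamma_+=\limsup_{n\to\infty}\frac{-\ln Q(n)}n,\qquad \gamma_-=\liminf_{n\to\infty}\frac{-\ln Q(n)}n .$$
We also consider the moments
$$\mathfrak m_p(\theta)=\sup_t\sum_x|x|^p\,|e^{-itH_\theta}(x,0)|^2 .$$

### Previous results

- Germinet and Jitomirskaya [GJ] proved $\int\mathfrak m_p<\infty$ for all $p$ when $\alpha$ is Diophantine.
- Jitomirskaya and Krüger [JK] proved $\gamma_->0$ when $\beta$ is sufficiently small, depending on $\lambda$. They asked whether the limit defining the rate always exists.
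- Jitomirskaya, Krüger and Liu [JKL] proved $\gamma_+=\gamma_-=L$ for Diophantine $\alpha$, and indicated how this would extend to $\beta=0$. They expected the statement to fail for $\beta>0$, but suggested that $\gamma_+=L$ might persist in the localized regime.
- Ge, You and Zhou [GYZ] obtained the lower rate for Diophantine $\alpha$ by reducibility methods.

The almost sure spectral transition is at $L=\beta$ [AYZ, JL]. For the countably many phases with $2\theta\in\alpha\mathbb Z+\mathbb Z$, Liu showed that it is at $L=2\beta$ [L1, L2]. To my knowledge, the rates $\gamma_\pm$ have not been determined for any frequency with $0<\beta<L$.

### New results

**Theorem A.** *For every $\lambda>1$ and every irrational $\alpha$,*
$$\gamma_+=L,\qquad \gamma_-=\max\{L-2\beta,\,0\}.$$
*The same formulas hold with $K$ in place of $Q$.*

Thus exponential dynamical localization in expectation holds if and only if $\lambda>e^{2\beta}$. The limit defining the rate exists if and only if $\beta=0$. The identity $\gamma_+=L$ holds even when the spectrum is singular continuous.

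**Theorem B.** *Let $L>\beta$. Put $p_*=L/(2\beta-L)$ if $L<2\beta$, and $p_*=\infty$ otherwise. Then $\mathfrak m_p(\theta)<\infty$ for almost every $\theta$ and all $p>0$, while*
$$\int_0^1\mathfrak m_p\,d\theta<\infty\quad(0<p<p_*),\qquad \int_0^1\mathfrak m_p\,d\theta=\infty\quad(p>p_*).$$

We make no claim at $p=p_*$.

The main tool is an exact sum rule for the products $\varphi(i)\varphi(i+n)$, which we test against interpolation polynomials. Simultaneous phase and frequency resonances are handled by a rank argument.

Several ingredients are classical. The constancy of the dual Wronskian is familiar from Aubry duality, see [AJ2]. The Lagrange interpolation step in §4 is Jitomirskaya's [J]. Lemma 1(a) is a variant of a product estimate in [AJ1]. The counting of localization centres follows [DJLS], and §7.2 uses Chambers' formula.

## 2. Preliminaries

Write $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$, so that $4\|x\|\le|e(x)-1|\le2\pi\|x\|$. Angles and arcs are normalized so that the circle has length 1. For a polynomial $F$, let $\|F\|=\max_{|z|=1}|F(z)|$. Eigenfunctions are real and $\ell^2$-normalized.

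Constants $C,c>0$ and terms $o(\cdot)$ may depend on $\lambda,\alpha$ and on fixed parameters. They are uniform in the phase, the energy and the eigenfunction.

We use the standard bounds
$$\frac1{2q_{k+1}}<\|q_k\alpha\|<\frac1{q_{k+1}},\qquad \|j\alpha\|\ge\|q_k\alpha\|\quad(0<|j|<q_{k+1}).$$
Put $\sigma(\theta)=\inf_{k\in\mathbb Z}\max(1,k^2)\|2\theta+k\alpha\|$. For $0<s<1/2$,
$$|\{\sigma<s\}|\le Cs,\qquad \int_0^1\min(1,s/\sigma)\,d\theta\le Cs\ln(1/s).\tag{1}$$

Let $\Sigma$ be the spectrum of $H_\theta$, which does not depend on $\theta$. Besides textbook spectral theory, we use three results.

**(F1)** [BJ] The Lyapunov exponent $L(E)$ equals $L$ for $E\in\Sigma$.

**(F2)** For $E\in\Sigma$, the cocycle
$$T(x)=\begin{pmatrix}(E-2\cos2\pi x)/\lambda&-1\\1&0\end{pmatrix}$$
over $x\mapsto x+\alpha$ has Lyapunov exponent $\max(0,2\pi|y|-L)$ on the line $\operatorname{Im}x=y$. This is [A, Appendix A] at coupling $1/\lambda$ and energy $E/\lambda$. That energy lies in the corresponding spectrum by Aubry duality.

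**(F3)** [JL] If $L>\beta$, then for almost every $\theta$ the operator $H_\theta$ has pure point spectrum, and each eigenfunction is $O(e^{-h|x|})$ for every $h<L-\beta$. We need no uniformity in the implied constant.

Let $P_m(\theta)=\det(E-H_\theta|_{[0,m-1]})$ and $T_m(x)=T(x+m\alpha)\cdots T(x+\alpha)$. The uniform subadditive upper bound [F] and compactness give, uniformly in $E\in\Sigma$,
$$|P_m(\theta)|\le e^{Lm+o(m)},\qquad \sup_{|\operatorname{Im}x|\le L/2\pi}\|T_m(x)\|\le e^{o(m)}.\tag{2}$$

Let $g_m$ be the lower left entry of $T_m$. Then $g_0=0$, $g_1=1$, and
$$g_{m+1}+g_{m-1}=v_mg_m,\qquad v_m(x)=(E-2\cos2\pi(x+m\alpha))/\lambda.$$
So $g_m$ is a trigonometric polynomial of degree $m-1$. Its Fourier coefficients satisfy, for $n\ge0$,
$$|\hat g_m(n)|\le e^{o(m)}\lambda^{-n},\qquad \hat g_m(n)=0\ \ (m\le n),\qquad |\hat g_{n+1}(n)|=\lambda^{-n}.\tag{3}$$
The first bound follows from (2) by shifting the contour.

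**Lemma 1.** *Let $q\ge2$.*

*(a) If $\zeta_1,\dots,\zeta_q$ lie one in each arc of a partition of the circle into $q$ equal arcs, then $q^{-C}\le\prod_j\max(|z-\zeta_j|,1/q)\le q^C$ for $|z|=1$.*

*(b) Suppose a subset $Z$ of the circle has at most $\nu$ points in each half-open arc of length $1/q$. Suppose $|z_*|=1$ and $|z_*-\zeta|\ge1/q$ for all $\zeta\in Z$. Then there is a polynomial $\Phi$ of degree $\nu q$ with $\Phi(z_*)=1$, $\Phi|_Z=0$ and $\|\Phi\|\le q^{C\nu}$.*

*Proof.* (a) The function $f(t)=\ln\max(|2\sin\pi t|,1/q)$ has variation $2\ln(2q)$, and $0\le\int f\le C/q$. The sum of its values at one point per arc differs from $q\int f$ by at most its variation.

(b) Partition the circle into $q$ equal arcs with $z_*$ as an endpoint. Add midpoints to $Z$, with multiplicity, until each arc contains $\nu$ points. Take $\Phi(z)=\prod(z-\zeta)/(z_*-\zeta)$ and apply (a) $\nu$ times. ∎

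## 3. The sum rule

Let $E\in\Sigma$, and let $u\in\ell^1(\mathbb Z)$ be real with $\|u\|_2\le1$. For $n\ge0$ put
$$t_i=\theta+(i+n/2)\alpha,\qquad z_i=e(t_i).$$
For $m\ge0$ and a polynomial $F$, define
$$S_n(m)=\sum_iu(i)u(i+n)\sin2\pi mt_i,\qquad \Lambda_n(F)=\sum_iu(i)u(i+n)\,[F(z_i)-F(\bar z_i)].$$
Let $D=S_0(1)$, so that $|D|\le1$.

**Lemma 2.** *(a) If $H_\theta u=Eu$, then*
$$|S_n(m)|=|D|\,|\hat g_m(n)|.\tag{4}$$
*Consequently, if $\deg F=O(N)$,*
$$|\Lambda_n(F)|\le e^{o(N)}\lambda^{-n}\|F\|.\tag{5}$$
*(b) If $q$ is a denominator of $\alpha$, the support of $u$ has diameter less than $q$, and $\deg F=O(q)$, then*
$$|\Lambda_n(F)|\le e^{o(q)}\big(\lambda^{-n}+\|(H_\theta-E)u\|_2\big)\|F\|.$$

*Proof.* Let $f=(H_\theta-E)u$. For real $x$ put
$$\psi_m(x)=\sum_ju(j)\,e\big(jx+m(\theta+j\alpha)\big),$$
and define $\rho_m$ in the same way with $f/\lambda$ in place of $u$. Then
$$\psi_{m+1}+\psi_{m-1}=v_m\psi_m+\rho_m,\qquad \psi_m(x+\alpha)=e(-\theta)\psi_{m+1}(x).$$
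Set $W_m=\operatorname{Im}(\psi_m\bar\psi_0)$. Expanding the product gives
$$\widehat W_m(n)=e(mn\alpha/2)\,S_n(m).$$
Since $W_0=0$ and $v_m$ is real, the two relations above yield
$$W_m(x)=g_m(x)W_1(x)+\sum_{j=1}^{m-1}g_{m-j}(x+j\alpha)\operatorname{Im}(\rho_j\bar\psi_0)(x),$$
$$W_1(x+\alpha)-W_1(x)=\operatorname{Im}(\rho_1\bar\psi_1)(x).$$
If $f=0$, then $W_1$ equals its mean $D$, and $W_m=Dg_m$. This proves (4).

In case (b), each product $\rho_j\bar\psi_l$ has $L^1$ norm at most $\|f\|_2$. The trigonometric polynomial $W_1$ has degree less than $q$, and $\|j\alpha\|>1/(2q)$ for $0<|j|<q$. Hence $\|W_1-D\|_\infty\le q^2\|f\|_2$. By (2) and (3),
$$|S_n(m)|\le e^{o(q)}(\lambda^{-n}+\|f\|_2)\qquad(m=O(q)).$$

Finally, the coefficients of $F$ are bounded by $\|F\|$, so $|\Lambda_n(F)|\le2\|F\|\sum_{m\le\deg F}|S_n(m)|$. This gives (5) and (b). ∎

## 4. The upper rate

### 4.1. A lower bound for $K$

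Let $z=E+i\eta$ with $E\in\Sigma$ and $\eta>0$, and let $G_\theta=(H_\theta-z)^{-1}$. Writing the resolvent as a time integral gives $K_\theta(n)\ge\eta|G_\theta(0,n)|$.

Let $\mu(\theta)=u(1)/u(0)$, where $u$ is the Weyl solution at $+\infty$. The standard identities are
$$G_\theta(0,n)=G_\theta(0,0)\prod_{j=0}^{n-1}\mu(\theta+j\alpha),\qquad \int_0^1\ln|\mu|\,d\theta=-L(z).$$
Since $|G_\theta(0,0)|\ge\operatorname{Im}G_\theta(0,0)\ge c(z)>0$, Jensen's inequality gives $K(n)\ge\eta\, c(z)e^{-nL(z)}$. Let $\eta\to0$. By upper semicontinuity of $L(z)$ and (F1),
$$\limsup_{n\to\infty}\frac{-\ln K(n)}{n}\le L.\tag{6}$$

### 4.2. An upper bound for $Q$ along a subsequence

Let $q$ be a large denominator, $n=\lfloor q/8\rfloor$ and $y=\lfloor q/2\rfloor-1$. Suppose $\sigma=\sigma(\theta)>0$. Let $\phi$ be any real solution of $H_\theta\phi=E\phi$ with $E\in\Sigma$, normalized by $\sum_{|x|\le2q}\phi(x)^2=1$.

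The determinant $P_{q-1}(\theta+j\alpha)$ is a polynomial of degree $q-1$ in
$$x_j=2\cos2\pi(\theta+c_j\alpha),\qquad c_j=j+(q-2)/2,$$
with leading coefficient of modulus $\lambda^{q-1}$. Let $j$ range over the $q$ integers with $c_j\in[-q/4,3q/4)$. We have
$$|x_j-x_i|=|1-e((i-j)\alpha)|\;|1-e(2\theta+(c_i+c_j)\alpha)|.$$

Any $q$ consecutive points of an $\alpha$-orbit lie one in each arc of some partition into $q$ equal arcs. They are also more than $1/(2q)$ apart in angle. So, for fixed $j$, at most one of the displayed factors with $i\ne j$ is less than $1/q$, and that factor is at least $c\sigma/q^2$. Lemma 1(a) gives $\prod_{i\ne j}|x_j-x_i|\ge\sigma q^{-C}$. By Lagrange's formula for the leading coefficient, some $j$ satisfies
$$|P_{q-1}(\theta+j\alpha)|\ge\sigma q^{-C}\lambda^q.$$

For $x\in[j,j+q-2]$, Cramer's rule gives
$$|P_{q-1}(\theta+j\alpha)\phi(x)|\le|P_{j+q-2-x}(\theta+(x+1)\alpha)\phi(j-1)|+|P_{x-j}(\theta+j\alpha)\phi(j+q-1)|.$$
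By (2), it follows that
$$|\phi(x)|\le\rho:=\sigma^{-1}\lambda^{-q/4}e^{o(q)}\qquad\text{when }|x-c_j|\le q/4+2.$$
This range contains $0$, or it contains both $y$ and $y+1$. Repeat the argument with $c_j\in(-3q/4,q/4]$. We conclude that either $|\phi(0)|\le\rho$, or $u=\phi\mathbf 1_{[-y,y]}$ satisfies $\|(H_\theta-E)u\|_2\le2\rho$.

In the second case consider the points $z_i$ with $0<|i|\le y$ and $\bar z_i$ with $|i|\le y$. At most one of them is closer than $1/q$ to $z_0$, and its distance is at least $c\sigma/q^2$. Lemma 1(b) with $\nu=4$, together with one linear factor, gives a polynomial $F$ of degree $O(q)$ that vanishes at all of them, with $F(z_0)=1$ and $\|F\|\le q^C/\sigma$. Then $\Lambda_n(F)=\phi(0)\phi(n)$, and Lemma 2(b) applies.

In both cases,
$$|\phi(0)\phi(n)|\le e^{o(q)}(\chi+\chi^2),\qquad \chi=\lambda^{-n}/\sigma.$$

The eigenfunction expansion has the form
$$f(H_\theta)(x,x')=\int_\Sigma f(E)\sum_{s=1}^2\phi_{E,s}(x)\phi_{E,s}(x')\,d\nu_\theta(E),$$
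with real solutions $\phi_{E,s}$ and a positive measure $\nu_\theta$. Integrating the last estimate therefore gives $Q_\theta(n)\le(4q+1)e^{o(q)}(\chi+\chi^2)$. Since also $Q_\theta\le1$, we get $Q_\theta(n)\le e^{o(q)}\min(1,\chi)$. By (1),
$$Q(n)\le e^{-Ln+o(n)}\qquad\text{along }n=\lfloor q_k/8\rfloor.$$
Together with (6), this proves that the upper rate is $L$ for both $Q$ and $K$.

## 5. Eigenfunction estimates

Throughout this section $\beta<L$, and $0<\gamma<h<L$ are fixed.

### 5.1. Centre and width

Let $\varphi$ be an eigenfunction with $\varphi(x)=o(e^{-h|x|})$. Put $M_\pm=\max_x|\varphi(x)|e^{\pm hx}$. Choose a point $a$ where $M_-$ is attained and a point $a+n$ where $M_+$ is attained. Define $M=M_+M_-$, and define $\xi$ by $e^{2h\xi}=M_+/M_-$.

Comparing the two maxima gives $a\le\xi\le a+n$. We call $\xi=\xi_\varphi$ the *centre* and $n=n_\varphi$ the *width* of $\varphi$. Directly from the definitions,
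$$|\varphi(x)|\le\sqrt M\,e^{-h|x-\xi|},\qquad |\varphi(a)\varphi(a+n)|=Me^{-hn},\qquad c\le M\le e^{hn}.\tag{7}$$
The last two inequalities use $\|\varphi\|_2=1$.

### 5.2. Clusters at scale $N$

Fix $\varepsilon\in(0,1)$, and let $A$ be a sufficiently large constant depending only on $L,h,\gamma$. For large $N$ put $R=AN$. Choose $q=q_k$ with $q_k\le100R<q_{k+1}$, and set
$$\delta=\|q\alpha\|,\qquad \omega=R\delta/q.$$
As $N\to\infty$ we have $q\to\infty$, and
$$R\delta<\tfrac1{100},\qquad \tfrac{\delta}{100}\le\omega\le R\delta,\qquad \delta\ge e^{-\beta q-o(q)}.\tag{8}$$
For $|j|\le6R$,
$$\|j\alpha\|=|j|\delta/q\ \text{ if }q\mid j,\qquad \|j\alpha\|\ge0.9/q\ \text{ otherwise}.\tag{9}$$
Thus an orbit segment splits into separated clusters, one for each residue class. All congruences below are modulo $q$.

**Lemma 3.** *(a) Let $I\subset[-3R,3R]$ be an interval of integers, and let $a\in I$. Let $z_i=e(t+i\alpha)$ and $w_i=e(t'\pm i\alpha)$, with a fixed sign. Let $a'\in I$ minimize $|w_i-z_a|$. There is a polynomial $\Phi$ of degree $O(N)$, with $\Phi(z_a)=1$ and $\|\Phi\|\le e^{o(N)}$, such that for $i\in I$,*
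$$\Phi(z_i)=0\ \ (i\not\equiv a),\qquad \Phi(w_i)=0\ \ (i\not\equiv a').$$
*(b) Let $l_1,\dots,l_m$ be nonzero integers with $|l_j|\le6R/q$, no value occurring more than twice. For $s\ge0$,*
$$\prod_j(s+|l_j|\delta)\ge e^{-o(N)}(s+\omega)^m.$$

*Proof.* (a) By (9) and the choice of $a'$, each prescribed zero is at angular distance at least $0.45/q$ from $z_a$. An arc of length $1/q$ contains at most $4(6R/q+1)$ of them. Apply Lemma 1(b), noting that $(R/q+1)\ln q=o(N)$.

(b) Order the $l_j$ by modulus, so that $|l_j|\ge j/4$. With $X=24R/q$,
$$s+|l_j|\delta\ge(s+\omega)\frac{|l_j|q}{6R}\ge(s+\omega)\frac jX.$$
Now use $m!/X^m\ge e^{-X}$. ∎

In the next two lemmas we assume
$$n_\varphi\le N,\qquad |\xi_\varphi|\le4N,\qquad \sigma(\theta)\ge e^{-N},\tag{H}$$
and we put
$$\sigma_*=\min_{|k|\le2R}\|2\theta+k\alpha\|\ \ge\ \frac{\sigma(\theta)}{4R^2}\ \ge\ e^{-2N}.$$

### 5.3. Weak phase resonance

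**Lemma 4.** *Assume (H) and $\sigma_*\ge\delta e^{-h\varepsilon N}$. For large $N$,*
$$M\le e^{o(N)}e^{-(L-h)n}\,\sigma_*^{-1}\,[\omega(\sigma_*+\omega)]^{-\ell},\qquad \ell=(n+2\varepsilon N)/q.$$

*Proof.* Use the points $z_i=e(t_i)$ of §3 with $n=n_\varphi$, and the point $a$ of §5.1. Let
$$I=[-R,R]\cap\mathbb Z,\qquad J=[\xi-n-\varepsilon N,\ \xi+\varepsilon N]\cap\mathbb Z,$$
so that $a\in J\subset I$. Take $a'$ and $\Phi$ from Lemma 3(a) with $w_i=\bar z_i$. Then $s:=\|t_a+t_{a'}\|\ge\sigma_*$.

Let $Z$ consist of the $m_1$ points $z_i$ with $i\in J\setminus\{a\}$, $i\equiv a$, and the $m_2$ points $\bar z_i$ with $i\in J$, $i\equiv a'$. Since $J$ is an interval,
$$m_1\le m_2,\qquad m_1\le\ell,\qquad m_2\le\ell+1=o(N).$$
Define
$$F(z)=\Phi(z)\prod_{\zeta\in Z}\frac{z-\zeta}{z_a-\zeta}.$$
For $i\in J$, the number $F(z_i)-F(\bar z_i)$ equals $1$ if $i=a$ and $0$ otherwise.

For $i=a'+lq\in I$ we have $\|t_a+t_i\|\ge\max(s,|l|\delta-s)\ge(s+|l|\delta)/3$. Lemma 3(b) therefore gives
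$$\prod_{\zeta\in Z}|z_a-\zeta|\ge e^{-o(N)}\,\omega^{m_1}\,s\,(s+\omega)^{m_2-1}.\tag{10}$$
Together with (8), this implies
$$\|F\|\le e^{o(N)}\sigma_*^{-1}[\omega(\sigma_*+\omega)]^{-\ell}\le e^{(6L+2)N}.\tag{11}$$

At the nodes indexed by $I$ there is a better bound. If $z=z_i$ with $i\equiv a$, then $\prod_Z|z-\zeta|\le e^{o(N)}\omega^{m_1}(s+\omega)^{m_2}$. If $z=\bar z_i$ with $i\equiv a'$, the same holds with $m_1$ and $m_2$ interchanged. That bound is no larger, because $m_1\le m_2$. At the other nodes $\Phi$ vanishes. So (10) gives
$$|F(z_i)|+|F(\bar z_i)|\le e^{o(N)}(1+\omega/s)\le e^{h\varepsilon N+o(N)}\qquad(i\in I).$$

By (7),
$$|\varphi(i)\varphi(i+n)|\le Me^{-hn}e^{-2h\operatorname{dist}(i,[\xi-n,\xi])}.$$
Hence the terms of $\Lambda_n(F)$ with $i\in I\setminus J$ contribute at most $Me^{-hn}e^{-h\varepsilon N+o(N)}$. Those with $i\notin I$ contribute at most $CMe^{-hn}e^{(6L+2)N-2h(A-5)N}$. The term $i=a$ has modulus $Me^{-hn}$.

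For large $A$ and $N$ we obtain $|\Lambda_n(F)|\ge\frac12Me^{-hn}$. Now apply (5) and (11). ∎

### 5.4. Strong phase resonance

When $\sigma_*\ll\delta$, the nodes occur in nearly coincident pairs. We estimate the weights of each pair together with their difference.

**Lemma 5.** *Suppose $h<L-2\beta$. Assume (H) and $\sigma_*<\delta e^{-h\varepsilon N}$. For large $N$ and all $x,y$,*
$$|\varphi(x)\varphi(y)|\le\sigma_*^{-1}e^{L\varepsilon N+o(N)}e^{-\gamma|x-y|}.$$

*Proof.* Choose $|k|\le2R$ with $\|2\theta+k\alpha\|=\sigma_*$. Put
$$\kappa=\sigma_*/\delta,\qquad \tau=e^{-\gamma\varepsilon N/4},$$
so that $e^{-2N}\le\kappa\le\tau^4$. Define symmetric matrices
$$X(x,y)=\varphi(x)\varphi(y),\quad \tilde X(x,y)=X(k-x,k-y),\quad Y=X-\tilde X,\quad B=\kappa\tilde X,$$
and let
$$\mathcal N=\sup_{x,y}e^{\gamma|x-y|}\max\big(|Y(x,y)|,|B(x,y)|\big).$$
Since $e^{\gamma|x-y|}|X(x,y)|\le\mathcal N/\kappa$, it suffices to bound $\mathcal N/\kappa$. Below, $C_1$ and $C_2$ depend only on $L,h,\gamma$.

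*Step 1: an extremal pair.* Applying (7) with $\gamma$ in place of $h$ gives $\mathcal N\ge c\kappa\ge e^{-3N}$. By (7) itself,
$$e^{\gamma|x-y|}|X(x,y)|\le e^{hN}e^{-(h-\gamma)(|x-\xi|+|y-\xi|)}.\tag{12}$$
The same holds for $\tilde X$ with $k-\xi$ in place of $\xi$. Hence $\mathcal N$ is attained at a pair, which we now denote $(a,a+m)$, with
$$0\le m\le C_1N,\qquad |a|\le2R+(4+C_1)N\le3R.$$

Put $y_i=e^{\gamma m}Y(i,i+m)/\mathcal N$ and $b_i=e^{\gamma m}B(i,i+m)/\mathcal N$. These numbers have modulus at most $1$, and $\max(|y_a|,|b_a|)=1$.

Let $z_i=e(\theta+(i+m/2)\alpha)$ and $w_i=\bar z_{k-m-i}=z_i\,e(-2\theta-k\alpha)$. Reindexing the second half of $\Lambda_m$ gives
$$\Lambda_m(F)=\sum_i\big[X(i,i+m)F(z_i)-\tilde X(i,i+m)F(w_i)\big].$$
Equivalently, term by term,
$$\frac{e^{\gamma m}}{\mathcal N}\Lambda_m(F)=\sum_i\Big[y_iF(z_i)+b_i\,\frac{F(z_i)-F(w_i)}\kappa\Big].\tag{13}$$

*Step 2: few coefficients are large.* Call $i$ and $j$ *far* if $|i-j|>m+\varepsilon N$. Given pairwise far indices $i_s$, consider the submatrices of $e^{\gamma m}Y/\mathcal N$ and $e^{\gamma m}B/\mathcal N$ with rows $i_s$ and columns $i_t+m$. Their $(s,t)$ entries are bounded by $e^{-\gamma(|i_t-i_s+m|-m)}$.

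For a nonidentity permutation $\pi$, the numbers $d_s=i_{\pi(s)}-i_s$ sum to zero, and one of them is less than $-m-\varepsilon N$. Thus
$$\sum_s(|d_s+m|-m)=\sum_s\big(|d_s+m|-(d_s+m)\big)\ge2\varepsilon N.$$
Every product of entries along $\pi$, each taken from either matrix, therefore has modulus at most $\tau^4$. This has two consequences.

1. Since $\operatorname{rank}Y\le2$, three pairwise far indices satisfy $|y_{i_1}y_{i_2}y_{i_3}|\le5\tau^4<\tau^3$.
2. Let $i,j$ be far. Both $B$ and $B+\kappa Y=\kappa X$ have rank one. Expanding their $2\times2$ minors gives $|b_ib_j|\le\tau^4$ and $|b_iy_j+b_jy_i|\le2\tau^4+2\kappa\le4\tau^4$. In particular, $|b_i|>\tau$ implies $|b_j|<\tau$ and $|y_j|<\tau$.

Let $\ell=\lfloor(m+\varepsilon N)/q\rfloor=o(N)$ and $\mathcal C=\{i\equiv a:|i|\le3R\}$. Put
$$U_1=\{i\in\mathcal C:\max(|y_i|,|b_i|)>\tau\},\qquad U_2=\{i\in\mathcal C:|b_i|>\tau\}.$$
We claim that
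$$\#U_1+\#U_2\le2\ell+2.\tag{14}$$
Elements of $\mathcal C$ that are not far differ by at most $\ell q$. If $U_2=\emptyset$, then $U_1$ has no three pairwise far elements, by the first consequence. Choosing intervals greedily from the left, we cover $U_1$ by two intervals of length $\ell q$, which gives (14).

If $U_2$ is nonempty with diameter $dq$, the second consequence gives
$$U_1\subset[\max U_2-\ell q,\ \min U_2+\ell q].$$
Then $\#U_1\le2\ell-d+1$ and $\#U_2\le d+1$, which again gives (14).

*Step 3: the test polynomial.* Apply Lemma 3(a) with $I=[-3R,3R]\cap\mathbb Z$. Here $a'=a$, because $\sigma_*<\delta/2$. Put
$$Z=\{z_i:i\in U_1\setminus\{a\}\}\cup\{w_i:i\in U_2\setminus\{a\}\},\qquad G(z)=\Phi(z)\prod_{\zeta\in Z}\frac{z-\zeta}{z_a-\zeta},$$
and
$$F(z)=\begin{cases}G(z)&\text{if }|b_a|\le\sqrt\tau,\\ G(z)(z-z_a)/\delta&\text{if }|b_a|>\sqrt\tau.\end{cases}$$
A point of $Z$ with index $a+lq$ is at distance at least $|l|\delta$ from $z_a$. By Lemma 3(b), $\prod_Z|z_a-\zeta|\ge e^{-o(N)}\omega^{\#Z}$. By (14), $\#Z\le2\ell+1$ in the first case and $\#Z\le2\ell$ in the second. In both cases
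$$\|F\|\le e^{o(N)}\delta^{-2\ell-1}\le\delta^{-1}e^{2\beta(m+\varepsilon N)+o(N)}\le e^{C_2N},\tag{15}$$
where the last step uses $\delta>\sigma_*\ge e^{-2N}$.

Consider the discs $|z-z_i|\le\delta$ with $i\in\mathcal C$. On them, $|z-\zeta|\le C\omega$ for $\zeta\in Z\cup\{z_a\}$, and $|\Phi(z)|\le(1+\delta)^{\deg\Phi}\|\Phi\|\le e^{o(N)}$. Hence $|F|,|G|\le e^{o(N)}$ there. Cauchy's estimate gives
$$|F(z_i)-F(w_i)|+|G(z_i)-G(w_i)|\le\kappa e^{o(N)}\qquad(i\in\mathcal C).\tag{16}$$

*Step 4: evaluation of (13).* Among the terms with $|i|\le3R$ and $i\ne a$, those with $i\notin\mathcal C$ or $i\in U_2$ vanish. For $i\in U_1\setminus U_2$ we have $F(z_i)=0$ and $|b_i|\le\tau$. For $i\in\mathcal C\setminus U_1$ we have $|y_i|,|b_i|\le\tau$. By (16), all these terms total at most $\tau e^{o(N)}$.

By (12) and (15), the terms with $|i|>3R$ total at most
$$Ce^{(h+3+C_2)N-(h-\gamma)(A-4)N}\le e^{-LN}\le\tau,$$
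provided $A$ is large.

The term $i=a$ has modulus at least $2\sqrt\tau$. In the first case this follows from $|y_a|=1$, $F(z_a)=1$ and (16). In the second case $F(z_a)=0$, $|G(w_a)|\ge\frac12$ and $|w_a-z_a|\ge4\kappa\delta$, so $|F(w_a)|\ge2\kappa$.

Thus $|\Lambda_m(F)|\ge\sqrt\tau\,\mathcal Ne^{-\gamma m}$. By (5) and (15),
$$\mathcal N/\kappa\le\sigma_*^{-1}\exp\big((\gamma-L+2\beta)m+(2\beta+\gamma/8)\varepsilon N+o(N)\big).$$
Since $\gamma+2\beta<L$, the lemma follows. ∎

### 5.5. Two consequences

**Proposition 6.** *Let $0<\gamma<h<L-2\beta$ and $\varepsilon\in(0,1)$. For large $N$, (H) implies*
$$|\varphi(x)\varphi(y)|\le\sigma(\theta)^{-1}e^{3L\varepsilon N}e^{-\gamma|x-y|}\qquad\text{for all }x,y.$$

*Proof.* In the case of Lemma 4, (8) gives $M\le\sigma_*^{-1}e^{4\beta\varepsilon N+o(N)}$, and we use (7). The other case is Lemma 5. In both cases $\sigma_*\ge\sigma(\theta)/(4R^2)$. ∎

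**Proposition 7.** *Let $0<L'<L-h$. There is $c_0>0$ with the following property. If $n=n_\varphi$ is large, $|\xi_\varphi|\le4n$ and $\sigma(\theta)\ge e^{-c_0n}$, then*
$$n\delta\,(\|2q\theta\|+n\delta)\le e^{-L'q},\qquad\delta=\|q\alpha\|,\tag{17}$$
*for a denominator $q=q(n)$ that tends to infinity with $n$.*

*Proof.* Choose $\varepsilon$ so that $L'':=(L-h-h\varepsilon)/(1+2\varepsilon)>L'$. Put $c_0=\min(1,h\varepsilon/2)$ and $N=n$. Then $\sigma_*\ge e^{-h\varepsilon n}$, so Lemma 4 applies. Since $M\ge c$, it gives
$$\omega(\sigma_*+\omega)\le e^{-L''q+o(q)}.$$
Finally, $n\delta\le q\omega$ and $\|2q\theta\|\le q\sigma_*+2R\delta=q(\sigma_*+2\omega)$. ∎

## 6. The localization halves of the theorems

Fix $0<h<L-\beta$. Call $\theta$ *$r$-good* if the conclusion of (F3) holds at $\theta$ and every eigenfunction satisfies
$$n_\varphi\le\tfrac14\max(r,|\xi_\varphi|).$$
An $r$-good phase is $r'$-good for all $r'\ge r$. Almost every phase that is not $r$-good has an eigenfunction with $n_\varphi>r/4$ and $|\xi_\varphi|<4n_\varphi$. So, for large $r$, Proposition 7 shows that almost every such phase satisfies
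$$\sigma(\theta)<e^{-c_0r/4},\qquad\text{or}\qquad\text{(17) holds for some }n>r/4.\tag{18}$$

For large $r$ and $r$-good $\theta$, the following hold.

**(G1)** If $|\xi_\varphi|\le r$, then $|\varphi(x)|\le e^{-h|x|/4}$ for $|x|\ge2r$. An eigenbasis contains at most $10r$ such eigenfunctions.

**(G2)** If $|\xi_\varphi|>r$, then $|\varphi(x)|\le e^{-h|\xi_\varphi|/4}$ for $|x|\le r/2$. Moreover, $\sum_{|\xi_\varphi|>r}|\varphi(0)|\le e^{-hr/5}$.

The pointwise bounds follow from $|\varphi(x)|\le e^{-h(|x-\xi|-n/2)}$, which is contained in (7). Each eigenfunction in (G1) has at least half its mass in $[-2r,2r]$, so Bessel's inequality gives the count. Applying that count at every $r'\ge r$ gives the sum in (G2).

### 6.1. Proof that $\gamma_-\ge L-2\beta$

We may assume $L>2\beta$. Fix $0<\gamma<h<L-2\beta$ and $L'\in(2\beta,L-h)$. For large $q$ we have $\delta^2>e^{-L'q}$, so (17) is impossible. By (18), for large $r$, almost every $\theta$ with $\sigma(\theta)\ge e^{-c_0r/4}$ is $r$-good.

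For large $x$ put $r=N=C_0x$, where $C_0=L\max(1,4/c_0,5/h)$. Almost every $\theta$ with $\sigma(\theta)\ge\lambda^{-x}$ is then $r$-good, and its eigenfunctions with $|\xi_\varphi|\le r$ satisfy (H). For any fixed $\varepsilon\in(0,1)$ and large $x$, Proposition 6, (G1) and (G2) give
$$Q_\theta(x)\le10r\,\sigma(\theta)^{-1}e^{3L\varepsilon r-\gamma x}+\lambda^{-x}.$$
Integrating with (1),
$$Q(x)\le Cx^2e^{-(\gamma-3LC_0\varepsilon)x}+C\lambda^{-x}.$$
The constant $C_0$ does not depend on this $\varepsilon$. Let $\varepsilon\to0$ and then $\gamma\to L-2\beta$. This proves $\gamma_-\ge L-2\beta$, and hence the same bound for $K$. It also proves Theorem B when $L>2\beta$.

### 6.2. Finite moments for $\beta<L\le2\beta$

Take a small $\eta>0$, and put $h=\eta/2$ and $L'=L-\eta$. For large $q$ we have $\delta\ge e^{-(\beta+\eta)q}$. So (17) with $n>r/4$ implies
$$r/4\le e^{(\beta-L/2+2\eta)q},\qquad \|2q\theta\|\le4r^{-1}e^{-(L-\beta-2\eta)q}.$$
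Sum the measures of these sets of phases over all $q$ allowed by the first inequality. By (18), the phases that are not $r$-good have outer measure at most
$$Cr^{-1-(L-\beta-2\eta)/(\beta-L/2+2\eta)}.$$
The exponent tends to $-p_*$ as $\eta\to0$. Thus, for every $p'<p_*$, there is a choice of $h$ for which
$$|\{\theta:\theta\text{ is not }r\text{-good}\}|\le Cr^{-p'}.\tag{19}$$

If $\theta$ is $r$-good with $r$ large, and $|x|\ge2r$, then (G1) and (G2) at radius $|x|/2$ give
$$Q_\theta(x)\le5|x|e^{-h|x|/4}+e^{-h|x|/10}.$$
By unitarity, $\mathfrak m_p(\theta)\le(2r)^p+C_p$. With (19), this shows that every $\mathfrak m_p$ is finite almost everywhere. Choosing $p<p'<p_*$ shows that $\int\mathfrak m_p<\infty$ for $p<p_*$.

## 7. The delocalization halves of the theorems

We use the following standard observation.

**(W)** Suppose $w\ge0$, $w(x)\to\infty$ as $|x|\to\infty$, and $\sup_t\sum_xw(x)|e^{-itH_\theta}(x,0)|^2\le\Omega<\infty$. Then some eigenfunction satisfies $\sum_xw(x)\varphi(x)^2\le\Omega$.

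Indeed, the RAGE theorem gives $\sum_\varphi\varphi(0)^2=1$. Eigenvalues are simple, so time averaging and Fatou's lemma give $\sum_\varphi\varphi(0)^2\sum_xw(x)\varphi(x)^2\le\Omega$.

For a denominator $q$, with $\delta=\|q\alpha\|$, and for $0<s<1/4$, let
$$\Theta=\{\theta:s\le\|2q\theta\|\le2s\},\qquad |\Theta|=2s.$$
For $\theta\in\Theta$ and $u=\varphi$, in the notation of §3,
$$|S_0(q)|\ge2s-2\pi\delta\sum_x|x|\varphi(x)^2.\tag{20}$$
Put $\Delta(t)=2\cos2\pi qt-2\cos2\pi qt_0$. For $\theta\in\Theta$,
$$|\Delta(t_i)|=4\,|\sin\pi iq\alpha|\,|\sin\pi(2q\theta+(i+n)q\alpha)|\le C|i|\delta\,(s+|i+n|\delta).\tag{21}$$

### 7.1. Completion of the proof of Theorem A

It remains to show that the lower rate of $K$ is at most $\max(L-2\beta,0)$. For $\beta=0$ this follows from (6). Let $\beta>0$, and suppose that the lower rate of $K$ exceeds some $\gamma>0$. Then
$$\Omega(\theta)=\sum_xe^{\gamma|x|}K_\theta(x)$$
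is integrable.

Fix $0<b<b'<\beta$. There are arbitrarily large denominators $q$ with $\delta\le e^{-b'q}$. Put $s=e^{-bq}$, and choose $\theta\in\Theta$ with $\Omega(\theta)\le C/s$. By (W), with $w(x)=e^{2\gamma|x|}$ and bound $\Omega(\theta)^2$, there is an eigenfunction with
$$|\varphi(x)|\le Cs^{-1}e^{-\gamma|x|}.$$
Since $\varphi$ is normalized, $\sum|x|\varphi(x)^2\le Cq$. So (20) gives $|S_0(q)|\ge s$ for large $q$. By (4) and (3), $|D|\ge se^{-o(q)}$.

Fix $\ell\in\mathbb N$ and let $n=\ell q$. The odd trigonometric polynomial $\sin(2\pi t)\Delta(t)^\ell$ equals $\sin2\pi(n+1)t$ plus a combination of sines of lower frequency. By (3) and (4),
$$|D|\lambda^{-n}=\Big|\sum_i\varphi(i)\varphi(i+n)\sin(2\pi t_i)\Delta(t_i)^\ell\Big|.$$
By (21) and $\delta\le s$, the right side is at most
$$C_\ell\,s^{2\ell-2}\sum_i(|i|+n)^{2\ell}e^{-\gamma(|i|+|i+n|)}\le s^{2\ell-2}e^{-\gamma n+o(q)}.$$
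Letting $q\to\infty$ gives
$$\gamma\ell+(2\ell-3)b\le L\ell.$$
Now let $\ell\to\infty$ and then $b\to\beta$. We obtain $\gamma\le L-2\beta$. In particular, no such $\gamma>0$ exists when $L\le2\beta$, including the case $\beta=\infty$.

Since $K\le Q\le1$, this together with §4 and §6.1 proves Theorem A. ∎

### 7.2. Completion of the proof of Theorem B

Let $\beta<L<2\beta$ and $p>p_*$. Note that $p_*>1$. Suppose that $\int\mathfrak m_p<\infty$.

Take denominators $q\to\infty$ with $\delta=e^{-\beta q+o(q)}$. Since $p>p_*$, we can fix $\eta>0$ with $3\eta<\beta-L/2-L/(2p)$. Put
$$s=\lambda^{-q/2},\qquad r=(s/\delta)e^{\eta q},\qquad \rho=(s/\delta)e^{-3\eta q}.$$
Then $s^{-1/p}=o(\rho)$. Also $r^{-p'}=o(s)$ for some $p'<p_*$, because $p_*(\beta-L/2)=L/2$.

By (19) and Markov's inequality, there is an $r$-good $\theta\in\Theta$ with $\mathfrak m_p(\theta)\le C/s$. By (W) and Jensen's inequality, some eigenfunction satisfies
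$$\sum_x|x|\varphi(x)^2\le(C/s)^{1/p}\le\rho.$$
Since $\rho=o(r)$, (G2) rules out $|\xi_\varphi|>r$. Hence (G1) applies to $\varphi$. Also, (20) gives $|S_0(q)|\ge s$.

*A lower bound for $|S_q(2q)|$.* Let $T_m^*$ and $g_m^*$ be defined like $T_m$ and $g_m$, with $\alpha$ replaced by its convergent of denominator $q$. For $m\le2q$, each factor changes by $O(\delta)$. Since $\delta$ is exponentially small, telescoping and (2) give
$$\|T_m-T_m^*\|\le\delta e^{o(q)}\qquad\text{on }|\operatorname{Im}x|\le L/2\pi.$$
Since $T_{2q}^*=(T_q^*)^2$, the Cayley–Hamilton theorem gives $g_{2q}^*=(\operatorname{tr}T_q^*)\,g_q^*$. The trace is $1/q$-periodic and has degree $q$, with leading coefficient of modulus $\lambda^{-q}$. This is Chambers' formula. As $\deg g_q^*=q-1$, it follows that $|\hat g_{2q}^*(q)|=\lambda^{-q}|\hat g_q^*(0)|$.

Using the error bound on the strip, we get
$$|\hat g_{2q}(q)|\ge\lambda^{-q}\big(|\hat g_q(0)|-\delta e^{o(q)}\big).$$
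Multiply by $|D|\le1$ and use (4). Since $\delta/s$ is exponentially small,
$$|S_q(2q)|\ge s^2\big(s-\delta e^{o(q)}\big)\ge s^3/2.\tag{22}$$

*An upper bound for $|S_q(2q)|$.* By (3) and (4), $S_q(q)=0$. Hence, with $n=q$,
$$S_q(2q)=\sum_i\varphi(i)\varphi(i+q)\sin(2\pi qt_i)\,\Delta(t_i).$$
For $|i|\le2r$ we have $|\sin2\pi qt_i|\le Cr\delta$, and (21) gives $|\Delta(t_i)|\le C|i|\delta\cdot r\delta$. We also have $\sum_i|i|\,|\varphi(i)\varphi(i+q)|\le\rho+q\le2\rho$. Using (G1) for $|i|>2r$,
$$|S_q(2q)|\le C(r\delta)^2\delta\rho+Ce^{-hr/2}=Cs^3e^{-\eta q}+Ce^{-hr/2}=o(s^3).$$
This contradicts (22). Therefore $\int\mathfrak m_p=\infty$ for $p>p_*$, which completes the proof of Theorem B. ∎
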